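\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{{\bf id}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\argmin}{argmin}

\begin{document}
\title[The $H^1$-projection for large data]{The $H^1$-projection onto area-preserving maps: large data and regularity up to the boundary}
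\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $H^1$-projection problem for arbitrary smooth data in a two-dimensional periodic channel with no-slip walls, and on the torus. The infimum over area-preserving diffeomorphisms is attained, and every minimizer is smooth up to the boundary. No smallness, and no bound on the gradient or the pressure, is assumed. The same holds for the incompressible neo-Hookean energy under any smooth load. The proof starts from an identity: shortening the images of the horizontal lines by their curvature preserves area and decreases the Dirichlet energy. As an application, the unsplit $H^1$-projection scheme on the torus converges, for all time and all finite-energy data, to the solution of the Navier--Stokes equations and to its Lagrangian flow.
\end{abstract}
\maketitle

\section{Introduction}

The simplest model of an incompressible elastic body leads to the problem of minimizing
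\begin{equation}\label{eq:E}
\cE(Z):=\int_\Omega\Big(\frac12|DZ|^2+V(x,Z)\Big)dx
\end{equation}
among maps with $\det DZ=1$ and $Z=\id$ on $\partial\Omega$. The potential $V$ describes the applied load. The energy is polyconvex \cite{Ball}, so in the plane the direct method yields a minimizer in a Sobolev class. It does not tell us whether the minimizer is a diffeomorphism, or whether it solves the equilibrium equations classically. Questions of this kind are among the basic open problems of elasticity \cite{Ball2}.

A special case is the \emph{$H^1$-projection problem}. Given a map $S$ and $a>0$, one minimizes
\begin{equation}\label{eq:J}
J_a(Z):=\frac12\norm{Z-S}_{L^2(\Omega)}^2+\frac a2\norm{DZ-DS}_{L^2(\Omega)}^2
\end{equation}
over volume-preserving $C^1$ diffeomorphisms that fix the boundary. Gangbo, Jacobs and Kim \cite{GJK} proved that this problem has a unique solution when $d\in\{2,3\}$ and $S$ is close to the identity in $W^{2,r}$, $r>d$. They construct a critical point by perturbation, and show that it minimizes because its pressure is small. For large data neither step is available. Our main result is the following.

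\medskip
{\it In a two-dimensional periodic channel with no-slip walls, every smooth map $S$ has an $H^1$-projection, and every projection is a diffeomorphism which is smooth up to the walls.}
\medskip

Let us describe the proof. Regularity theory for minimizers needs competitors, and these are hard to build under the constraint $\det DZ=1$. We obtain them from the equation
\begin{equation}\label{eq:flow}
\partial_tZ=\frac{\partial_1^2Z}{|\partial_1Z|^2},
\end{equation}
which moves the image of each horizontal line by its curvature. This flow preserves the constraint and the boundary condition, and it satisfies
\begin{equation}\label{eq:diss}
\frac{d}{dt}\int_\Omega\frac12|DZ|^2=-\int_\Omega|\nabla\log\partial_1Z|^2,
\end{equation}
where $\partial_1Z$ is read as a complex number. A minimizing sequence can lose almost no energy, so its limit has $\log\partial_1Z\in H^1$. The same holds for the inverse map.

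This estimate is scale invariant and involves one direction only. To reach a Lipschitz bound we write $\frac12|DZ|^2$, up to a bounded term, as the sum of two pressures: that of $Z$ and that of $Z^{-1}$. In the interior, the averages of each pressure change from one scale to the next by a quadratic quantity, which is summable. At a wall there is also a linear term, which adds up to the Hilbert transform of the wall shear and need not be bounded. However, $Z$ and $Z^{-1}$ have opposite wall shears, and the two linear terms cancel.

The projection problem arises in fluid mechanics as one step of a viscous version of Brenier's scheme for the Euler equations \cite{Brenier}. In \cite{GJK} this scheme is replaced by a split scheme, which is shown to converge for a short time. In the last section we return to the original scheme and prove its convergence on the torus for all time.

\section{Summary of main results}

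Let $\TT$ be a circle of any length. Throughout, $\Omega$ is either the \emph{channel} $\TT\times(0,1)$ or the \emph{torus} $\TT\times(\RR/\mathbb Z)$. Maps are lifted to the plane and written as the identity plus a periodic function. We set
\[
\cD:=\{Z:\ Z\text{ is a $C^1$ diffeomorphism of }\bar\Omega,\ Z-\id\text{ periodic},\ \det DZ=1,\ Z=\id\text{ on }\partial\Omega\}.
\]
A potential $V(x,y)$ is \emph{admissible} if it is smooth, is unchanged when $x$ and $y$ are shifted by the same period, and satisfies $V\ge c|y-x|^2-C$ for some $c>0$. In the channel we also allow $V\geq -C(1+|y-x|)$, which covers all smooth dead loads. On $\cD$ we have $J_a=a\,\cE+\text{const}$ for the admissible potential
\[
V=\frac1{2a}|y-S(x)|^2+\Delta S(x)\cdot(y-x).
\]

\begin{thm}[Existence and regularity]\label{thm:main}
Let $V$ be admissible. Every minimizing sequence for $\cE$ in $\cD$ has a subsequence that converges uniformly and strongly in $H^1$ to a minimizer $Z\in\cD$. Every minimizer belongs to $C^\infty(\bar\Omega)$, and there is $p\in C^\infty(\bar\Omega)$ with
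\[
\Delta Z-\nabla_yV(x,Z)=\nabla p(Z).
\]
In particular, these conclusions hold for $J_a$ whenever $a>0$ and $S-\id$ is smooth and periodic.
\end{thm}

Uniqueness cannot be expected for all large data.

\begin{thm}[Uniqueness]\label{thm:unique}
Fix $a>0$. The maps $S$ for which $J_a$ has exactly one minimizer in $\cD$ are dense in $C^\infty$. On the other hand, in the channel, the map $S(x)=(x_1,1-x_2)$ has infinitely many projections when $a$ is small.
\end{thm}

\begin{remark}
Theorem \ref{thm:main} does not cover curved walls or dimension three, both of which are allowed in the small-data theorem of \cite{GJK}. If the horizontal lines are replaced by curved ones, then \eqref{eq:diss} acquires a curvature term that we cannot bound by the energy.
\end{remark}

We now compare with earlier work. Bauman, Owen and Phillips \cite{BOP} proved maximum principles and a priori estimates for solutions of the planar equations that are assumed to be regular. Evans and Gariepy \cite{EG} proved partial interior regularity for minimizers that are assumed to be Lipschitz and nondegenerate. Chaudhuri and Karakhanyan \cite{CK,Kara} derived the equilibrium equations under integrability hypotheses, and obtained H\"older estimates under a sign condition on a dual pressure. Smooth equilibria are known to be global minimizers when the load or the pressure satisfies a smallness or convexity condition \cite{Zhang,GKLP,GJK}. Polyconvexity alone does not give regularity, even for maps of two variables: see the recent example of Guerra and Tione \cite{GT}, with values in $\RR^6$. We know of no earlier theorem that gives regularity up to the boundary for minimizers with large data under the constraint $\det DZ=1$.

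Several ideas in the proof come from elsewhere. Estimating a minimizer by the dissipation along an auxiliary flow is the flow interchange method of Matthes, McCann and Savar\'e \cite{MMS}. Wang \cite{Wang} deformed area-preserving maps of closed surfaces by a different curvature flow. The parametrization \eqref{eq:flow} of curve shortening is used in \cite{DD}. The use of a second pressure goes back to \cite{BOP,Kara}, and our summation over scales is modeled on Wente's inequality \cite{Wente}.

\subsection{Applications to Navier--Stokes}
Let $\Omega$ be the torus, $\mu>0$ the viscosity and $\tau>0$ the time step. Starting from $X_0=\id$ and a smooth field $v_0^\tau$, define
\begin{equation}\label{eq:scheme}
\begin{gathered}
Z_{n+1}\in\argmin_{Z\in\cD}\ \frac12\Big\lVert\frac{Z-\id}{\tau}-v_n^\tau\Big\rVert_{L^2}^2+\frac{\mu\tau}2\Big\lVert\frac{DZ-I}\tau\Big\rVert_{L^2}^2,\\
v_{n+1}^\tau=\frac{\id-Z_{n+1}^{-1}}{\tau},\qquad X_{n+1}=Z_{n+1}\circ X_n.
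\end{gathered}
\end{equation}
This is the unsplit scheme from the introduction of \cite{GJK}. By Theorem \ref{thm:main}, it is defined for all $n$ and all $\tau$, and the iterates are smooth.

\begin{thm}\label{thm:NS}
Let $v_0\in L^2(\Omega)$ be divergence free, and suppose $v_0^\tau\to v_0$ in $L^2$. Let $v$ be the Leray solution of the Navier--Stokes equations with datum $v_0$, and let $X$ be its DiPerna--Lions flow. For every $T>0$ and any choice of minimizers in \eqref{eq:scheme}, the following hold as $\tau\to0$, uniformly for $n\tau\le T$:
\begin{itemize}
\item[(a)] $v_n^\tau-v(n\tau)\to0$ in $L^2(\Omega)$;
\item[(b)] $X_n-X(n\tau)\to0$ in measure.
\end{itemize}
\end{thm}

\section{Curve shortening and the tangential estimate}

We identify $\RR^2$ with $\mathbb C$. The subscripts $1,2$ denote partial derivatives, $\{u,v\}:=u_1v_2-u_2v_1$, and $F:=DZ$. Where $Z_1\ne0$ we put
\[
L:=\log Z_1=\log\rho+i\vp,\qquad\zeta:=Z_2/Z_1,\qquad\cV:=Z_{11}/\rho^2=L_1/\bar Z_1.
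\]
Only local branches of $L$ are used. If $\det F=1$, then $|F^{-1}|=|F|$ and $1/\rho\le|Z_2|$. The standard results that we quote are listed in Appendix \ref{app:B}.

\begin{lemma}\label{lem:id}
Let $Z$ be smooth with $Z_1\neq0$, and let $J=\det F$. Then
\begin{equation}\label{eq:id1}
\cof(F)^T\cV=\big(J_1/\rho^2-\vp_2,\ \vp_1\big).
\end{equation}
If $J\equiv1$, then also
\begin{equation}\label{eq:id2}
\Delta Z\cdot\cV=|\nabla L|^2+\{\log\rho,\re\zeta\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\im\zeta=J/\rho^2$, and $Z_{12}=Z_{21}$ reads $\zeta_1=L_2-\zeta L_1$. The left side of \eqref{eq:id1} equals $(\im(\bar L_1\zeta),\vp_1)$. The imaginary part of the equation for $\zeta_1$ gives $\im(\bar L_1\zeta)=J_1/\rho^2-\vp_2$.

For \eqref{eq:id2}, note that $Z_{11}\cdot\cV=|L_1|^2$ and $Z_{22}=(\zeta_2+\zeta L_2)Z_1$. Therefore
\begin{align*}
Z_{22}\cdot\cV&=\re(\bar\zeta_1L_2)+\re\{L,\bar\zeta\}+\re(\bar\zeta\bar L_2L_1)\\
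&=|L_2|^2-2\im\zeta\,\{\log\rho,\vp\}+\{\log\rho,\re\zeta\}+\{\vp,\im\zeta\}.
\end{align*}
Since $\im\zeta=\rho^{-2}$, the second and fourth terms cancel.
\end{proof}

Let $\cD_0$ be the set of smooth maps in $\cD$ that equal $\id$ near $\partial\Omega$.

\begin{lemma}\label{lem:flow}
For every initial datum in $\cD_0$, equation \eqref{eq:flow} has a smooth solution $Z(t)\in\cD_0$ for all $t\geq0$. It satisfies \eqref{eq:diss}, and $\norm{Z(t)-\id}_{L^\infty}$ is nonincreasing.
\end{lemma}

\begin{proof}
For fixed $x_2$, the curve $Z(\cdot,x_2)$ is embedded and noncontractible in a flat torus. (We regard the channel as a subset of a torus.) By Grayson's theorem, its curve shortening flow is smooth for all time.

On the moving curve, with arclength $s$, solve $\partial_tx_1=\partial_s^2x_1$, starting from the given parameter $x_1$. The maximum principle keeps $\partial_sx_1$ positive, so $x_1$ remains a regular parameter. In this parameter the curve solves \eqref{eq:flow}. The equation is strictly parabolic, so the solution depends smoothly on $x_2$. Lines near the walls do not move.

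By \eqref{eq:id1},
\[
\partial_tJ=\dv(\cof(F)^T\cV)=\partial_1(J_1/\rho^2),
\]
so $J\equiv1$. Extended by the identity outside the channel, $Z(t)$ is a proper local diffeomorphism of the plane, and hence a diffeomorphism. Integrating \eqref{eq:id2} gives \eqref{eq:diss}, since the Jacobian has integral zero. Finally, $w=Z-\id$ solves $\partial_tw=w_{11}/\rho^2$, which gives the last claim.
\end{proof}

Fix a minimizing sequence $(Z^n)$ for $\cE$. By Lemma \ref{lem:density} we may assume $Z^n\in\cD_0$. The maps $Z^n$ and their inverses are bounded in $H^1$. Being planar homeomorphisms, they are equicontinuous by the Courant--Lebesgue lemma. Along a subsequence they converge uniformly, and weakly in $H^1$, to mutually inverse measure-preserving homeomorphisms $Z$ and $W$. \emph{From here to the end of Section \ref{sec:proof}, $Z$ and $W$ denote these limits.}

The problem is symmetric under inversion, because for $Y\in\cD$
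\begin{equation}\label{eq:sym}
\cE(Y)=\int_\Omega\Big(\frac12|DY^{-1}|^2+V(Y^{-1}(y),y)\Big)dy,
\end{equation}
and the potential with its arguments exchanged is admissible. Every statement that we prove for $Z$ therefore also holds for $W$.

\begin{prop}\label{prop:tan}
The sequence can be replaced by a minimizing sequence in $\cD_0$, with the same limit, for which $\sup_n\int_\Omega|\nabla L^n|^2<\infty$. Consequently $\det DZ=1$ and $Z_1=e^L$ with $\nabla L\in L^2(\Omega)$, and near each wall $L$ has a branch with zero trace.
\end{prop}

\begin{proof}
Choose $\delta_n\downarrow0$ with $\cE(Z^n)\le\inf_\cD\cE+\delta_n^2$, and run the flow from $Z^n$. Write $I(t)=\int_\Omega|\nabla L|^2$. The displacement is uniformly bounded, and $|\cV|\le|Z_2||\nabla L|$. Hence
\[
\frac d{dt}\cE\le-I+C\int_\Omega|Z_2||\nabla L|\le-\frac12I+C\int_\Omega|F|^2.
\]
By Gronwall's inequality, the Dirichlet energy is bounded for $t\le1$. Since $\cE$ cannot fall below its infimum, $\int_0^{\delta_n}I\,dt\le C\delta_n$.

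Choose $t_n\le\delta_n$ with $I(t_n)\le C$. Then $\cE(Z^n(t_n))\le\cE(Z^n)+C\delta_n$ and $\norm{Z^n(t_n)-Z^n}_{L^1}\le C\delta_n$. So $Z^n(t_n)$ is the required sequence, which we rename $Z^n$.

Since $|\log\rho|\le\log|F|$, suitable branches $L^n$ are bounded in $H^1$. By Trudinger's inequality, a subsequence of $Z^n_1=e^{L^n}$ converges in every $L^k$, $k<\infty$. The remaining claims follow.
\end{proof}

By the trace theorem, $L^n(\cdot,x_2)$ and $L(\cdot,x_2)$ are bounded in $H^{1/2}$, uniformly in $x_2$. This has three consequences, valid for every $k<\infty$:
\begin{equation}\label{eq:leaf}
\begin{gathered}
\sup_{x_2}\norm{\rho^{\pm1}}_{L^k(\TT)}<\infty,\qquad\sup_{x_2}\norm{Z_1(\cdot+h,x_2)-Z_1(\cdot,x_2)}_{L^1(\TT)}\lesssim|h|^{1/2},\\
Z_1^n\to Z_1\quad\text{in }C([0,1];L^k(\TT)).
\end{gathered}
\end{equation}
Moreover $\partial_1Z_2=Z_1L_2$, so $Z_2^n$ and $Z_2$ are bounded in $L^2(0,1;W^{1,3/2}(\TT))$.

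\section{Strong convergence and the Euler--Lagrange equations}

The flow does not smooth in the vertical direction, so $Z_2^n$ might still oscillate or concentrate. We exclude this with a second family of competitors, which are thin shears.

\begin{lemma}\label{lem:strong}
$Z^n\to Z$ strongly in $H^1$. In particular $\cE(Z)=\inf_\cD\cE$.
\end{lemma}

\begin{proof}
Let $D^n=Z_2^n-Z_2$. Fix $\chi\in C^\infty(\TT)$ and set
\[
s_n(x_2)=\int_\TT\chi\,Z_1\cdot D^n\,dx_1.
\]
Then $s_n\rightharpoonup0$ in $L^2(0,1)$. We claim that the convergence is strong.

Given $\theta>0$, choose $B_n\in C_c^\infty(0,1)$ with $\norm{B_n''+\theta s_n}_{L^2}\to0$. This is possible because the two moments of $s_n$ that obstruct it tend to zero. Then $B_n\to0$ in $C^1$. For large $n$, the relations
\[
x_1=y_1+\chi(y_1)B_n'(x_2),\qquad y_2=x_2+\chi'(y_1)B_n(x_2)
\]
define a map $\Psi_n:y\mapsto x$ in $\cD_0$, and $\Psi_n\to\id$ uniformly. The columns of $D(Z^n\circ\Psi_n)$ are
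\[
(1+\chi'B_n')Z_1^n-\chi''B_nN_n\quad\text{and}\quad N_n,\qquad\text{where }N_n=\frac{Z_2^n+\chi B_n''Z_1^n}{1+\chi'B_n'}.
\]
Using \eqref{eq:leaf} and $B_n''\rightharpoonup0$, we obtain
\begin{align*}
o(1)\le\cE(Z^n\circ\Psi_n)-\cE(Z^n)&=\int_\Omega\Big(\chi B_n''\,Z_1^n\cdot Z_2^n+\frac12|\chi B_n''Z_1^n|^2\Big)+o(1)\\
&\le(-\theta+C\theta^2)\norm{s_n}_{L^2}^2+o(1).
\end{align*}
Taking $\theta$ small proves the claim.

Both Jacobian determinants equal one, so $\im(\bar Z_1D^n)=\im\big((\bar Z_1-\bar Z_1^n)Z_2^n\big)$. This tends to zero in $L^2(0,1;L^1(\TT))$. Thus $\int_\TT\chi\bar Z_1D^n\,dx_1\to0$ in $L^2(0,1)$ for every $\chi$.

The functions $Z_1(\cdot,x_2)$ form a compact subset of $L^2(\TT)$, and each of them is nonzero almost everywhere. By the usual compactness argument, for each $\ve>0$ there are finitely many $\chi_j$ and a constant $C$ such that, for all $D$ and all $x_2$,
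\[
\norm D_{L^2(\TT)}\le\ve\norm D_{W^{1,3/2}(\TT)}+C\sum_j\Big|\int_\TT\chi_j\bar Z_1(\cdot,x_2)D\,dx_1\Big|.
\]
Apply this to $D^n$, integrate its square in $x_2$, and let first $n\to\infty$ and then $\ve\to0$.
\end{proof}

Let $\psi_t$ be the flow of a smooth, compactly supported, divergence-free field. Lemma \ref{lem:strong} gives $\cE(\psi_t\circ Z)\ge\cE(Z)$, and the same holds for $W$. Differentiating at $t=0$, we find distributions $p(y)$ and $p^*(x)$ such that
\begin{equation}\label{eq:EL}
\nabla p=\dv\big((FF^T)\circ W\big)+f\circ W,\qquad\nabla p^*=\dv(F^{-1}F^{-T})+f^*.
\end{equation}
Here $f=-\nabla_yV(x,Z)$ and $f^*=-\nabla_xV(x,Z)$ are bounded. Inversion exchanges $p$ and $p^*$.

Put $\sigma:=Z_1\cdot Z_2$ and $G:=|\nabla L|$. The second equation in \eqref{eq:EL} reads
\begin{equation}\label{eq:pstar}
p_1^*=\partial_1|Z_2|^2-\sigma_2+f^*\cdot e_1,\qquad p_2^*=\partial_2|Z_1|^2-\sigma_1+f^*\cdot e_2.
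\end{equation}
The derivatives $Z_{11}$ and $Z_{12}$ are bounded by $\rho G$. Hence
\begin{equation}\label{eq:g}
|p_2^*|+|\sigma_1|+|p_1^*+\sigma_2|\lesssim g:=1+|F|\rho G.
\end{equation}
Observe that $\partial_2p_1^*=\partial_1p_2^*$ and $\partial_1p_1^*=\partial_1(p_1^*+\sigma_2)-\partial_2\sigma_1$. So Ne\v cas' inequality gives, on a Lipschitz domain $Q\subset\Omega$ and for $1<s<\infty$,
\begin{equation}\label{eq:necas}
\norm{p_1^*-(p_1^*)_Q}_{L^s(Q)}\lesssim\norm g_{L^s(Q)},
\end{equation}
where $(\cdot)_Q$ is the mean. Finally, $Z_2=(\sigma+i)/\bar Z_1$, so
\begin{equation}\label{eq:gradF}
|\nabla F|\lesssim|\nabla\sigma|/\rho+|F|G.
\end{equation}

\section{Estimates and the Lipschitz bound}

\subsection{Second derivatives}

\begin{lemma}\label{lem:W2s}
$F$ and $p^*$ belong to $W^{1,s}(\Omega)$ for every $s<2$.
\end{lemma}

\begin{proof}
We first show that $F\in L^k$ for some $k>2$. Let
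\[
b(x_2)=1+\norm{Z_2(\cdot,x_2)}_{W^{1,3/2}(\TT)}.
\]
Then $b\in L^2(0,1)$, and $b$ controls the $C^{1/3}$ norm of $Z_2(\cdot,x_2)$. It follows that $g\in L^1(\Omega)$.

Let $\sigma^\ve$ be the mollification of $\sigma$ in $x_1$ at scale $\ve\le1$. By \eqref{eq:g}, $\sigma_{22}=\partial_2h+\partial_1h'$ with $h,h'\in L^1$. Mollifying and integrating twice in $x_2$ gives $\norm{\sigma^\ve}_{L^\infty}\lesssim\ve^{-2}$. By \eqref{eq:leaf}, $\norm{\sigma-\sigma^\ve}_{L^1(\TT)}\lesssim\ve^{1/3}b$. The choice $\ve=b^{-3/7}$ yields $\norm\sigma_{L^1(\TT)}\lesssim b^{6/7}$.

Since $|Z_2|\le(|\sigma|+1)/\rho$, we deduce $\int_\TT|Z_2|^{1/2}dx_1\lesssim b^{3/7}$. Let $m=\max_{x_1}|Z_2|$. Then $|Z_2|\ge m/2$ on an interval of length at least $c(m/b)^3$, so $m\lesssim b^{48/49}$. Thus $F\in L^{49/24}$.

Now suppose $F\in L^k$ with $k>2$. Then $g\in L^s$ whenever $1>1/s>1/k+1/2$. By \eqref{eq:g}--\eqref{eq:gradF}, both $\nabla p^*$ and $\nabla F$ belong to $L^s$ for these $s$. In addition, $\partial_1F\in L^{s'}$ for all $s'<2$. The anisotropic Sobolev inequality gives $F\in L^{k'}$ for all $k'<2k$, and we iterate.
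\end{proof}

The same holds for $DW$ and $p$. Since $Z$ and $W$ preserve measure and have gradients in every $L^k$, composition with them preserves $\bigcap_{s<2}W^{1,s}$, obeys the chain rule, and leaves traces unchanged. The first equation in \eqref{eq:EL} becomes
\begin{equation}\label{eq:strong}
\Delta Z+f=\nabla p(Z).
\end{equation}
We have $F^{-1}F^{-T}=|F|^2I-F^TF$ and $\dv(F^TF)=F^T\Delta Z+\nabla\frac12|F|^2$. So \eqref{eq:EL} and \eqref{eq:strong} give, after adding a constant to $p$,
\begin{equation}\label{eq:sum}
p^*(x)+p(Z(x))=\frac12|F(x)|^2-V(x,Z(x)).
\end{equation}
On a wall we have $Fe_1=e_1$. Let $\gamma$ be the trace of the \emph{wall shear} $e_1\cdot Z_2$. Because $DW=F^{-1}\circ W$, the wall shear of $W$ is $-\gamma$.

\subsection{Local estimates}
In this section radii are dyadic and at most a fixed $r_0$, which is small compared with the dimensions of $\Omega$. Constants may depend on $Z$, but not on the point or the radius. Let $Q_r(x)=B_r(x)\cap\Omega$, and let $\norm\cdot_{s,r}$ be the $L^s$ norm on $Q_r(x)$ for the normalized measure. We write $d(x)$ for the distance to $\partial\Omega$, with $d\equiv\infty$ on the torus. Finally, set
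\[
\cM(x):=\sup_{r\le r_0}\norm F_{100,r}\geq1.
\]

\begin{lemma}\label{lem:local}
There are numbers $\alpha_r(x)$ such that $\ve(r_1)^2:=\sup_x\sum_{r\le r_1}\alpha_r(x)^2$ is finite, tends to zero with $r_1$, and
\begin{align}
r\norm{\nabla F}_{3/2,r}&\lesssim\cM(x)\alpha_r(x),\label{eq:osc}\\
r\norm{\nabla p^*}_{5/3,r}&\lesssim\cM(x)\qquad\text{if }r\ge d(x)/2.\label{eq:oscp}
\end{align}
\end{lemma}

\begin{proof}
Let $a_r=r+r\norm G_{7/4,r}$. H\"older's inequality on dyadic annuli gives
\[
a_r^2\lesssim r^2+\sum_{t\le r}(t/r)^{1/4}\int_{Q_t\setminus Q_{t/2}}G^2.
\]
Hence $\sum_{r\le r_1}a_r^2\lesssim r_1^2+\int_{Q_{r_1}(x)}G^2$, which tends to zero uniformly in $x$. The numbers
\[
\alpha_r:=\sum_{r\le t\le r_0}(r/t)^{1/2}a_t
\]
inherit this property.

Let $\log\rho_r$ be the mean of $\log\rho$ on $Q_r(x)$. Trudinger's and Jensen's inequalities give $\norm{(\rho/\rho_r)^{\pm1}}_{100,r}\lesssim1$ and $\rho_r^{\pm1}\lesssim\cM$. We also have $|\log\rho_{2r}-\log\rho_r|\lesssim a_{2r}$ and $\sum a_r^2\lesssim1$. By Cauchy--Schwarz, $\rho_t\lesssim(t/r)^{1/2}\rho_r$ for $t\ge r$.

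H\"older's inequality now gives $t\norm g_{5/3,t}\lesssim\cM\rho_ta_t$. Apply \eqref{eq:necas} on each $Q_t(x)$ with $r\le t\le r_0$, and add the differences of consecutive means. Together with \eqref{eq:g}, this gives
\[
r\norm{\nabla p^*}_{5/3,r}+r\norm{\nabla\sigma}_{5/3,r}\lesssim\sum_{t\ge r}\frac rt\,\cM\rho_ta_t\lesssim\cM\rho_r\alpha_r.
\]
Then \eqref{eq:osc} follows from \eqref{eq:gradF}. If $r\ge d(x)/2$, then $\rho_r\lesssim1$, because $\log\rho$ has zero trace. This proves \eqref{eq:oscp}.
\end{proof}

Fix a smooth radial function $\omega\geq0$ of integral one, supported in $\{1/2<|z|<1\}$, and let $\omega_r=r^{-2}\omega(\cdot/r)$. Write $\av u_{z,r}$ for the average of $u$ over $\Omega$ with the weight $\omega_r(\cdot-z)$, normalized to have mass one. Let $K$ be the compactly supported radial solution of $\Delta K=\omega_{2r}-\omega_r$, centered at $z$. Then $|\nabla K|\lesssim1/r$, and $\nabla K=0$ outside $B_{2r}(z)$.

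\begin{lemma}\label{lem:inc}
Let $o=r\norm{\nabla F}_{3/2,2r}$, computed at $z$. If $B_{2r}(z)\subset\Omega$, then
\[
\av{p^*}_{z,r}-\av{p^*}_{z,2r}=O(o^2+r).
\]
If $z$ lies on the wall $\{x_2=0\}$, then
\[
\av{p^*}_{z,r}-\av{p^*}_{z,2r}=2\int_{\{x_2=0\}}\gamma\,\partial_1K\,dx_1+O(o^2+r).
\]
\end{lemma}

\begin{proof}
The left side is $\int_\Omega\nabla K\cdot\nabla p^*$ in the first case. In the second case it is twice this integral, since $K_2=0$ on the wall. By \eqref{eq:pstar},
\[
\nabla K\cdot\nabla p^*=Z_2\cdot\{K,Z_1\}-Z_1\cdot\{K,Z_2\}+\nabla K\cdot f^*.
\]
The last term contributes $O(r)$. In the first two terms, replace the factors $Z_1,Z_2$ in front of the brackets by their means on $Q_{2r}(z)$. In the second case, replace $Z_1$ by its trace $e_1$ instead. By the Sobolev--Poincar\'e inequality, the factors change by $O(o)$ in $\norm\cdot_{3,2r}$, so the integral changes by $O(o^2)$.

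It remains to integrate the brackets. In the first case $\int_\Omega\{K,u\}=0$. In the second, $\int_\Omega\{K,u\}=-\int_{\{x_2=0\}}uK_1\,dx_1$. This vanishes for $u=Z_1$, which is constant on the wall, and it gives the stated term for $u=e_1\cdot Z_2$.
\end{proof}

\subsection{Cancellation of the two pressures}

\begin{prop}\label{prop:lip}
$F\in L^\infty(\Omega)$.
\end{prop}

\begin{proof}
Let $\tilde\cM$ be the analogue of $\cM$ for $W$. Fix $r_1\le r_0/32$, and let $\ve$ be the larger of the numbers $\ve(8r_1)$ for $Z$ and for $W$. Take $x$ such that $x$ is a Lebesgue point of $p^*$ and $y=Z(x)$ is a Lebesgue point of $p$. Put $m=\cM(x)+\tilde\cM(y)$. We claim that
\begin{equation}\label{eq:point}
|p^*(x)+p(y)|\lesssim\ve^2m^2+m\log m+C(r_1).
\end{equation}

Let $r(x)$ be the largest dyadic radius not exceeding $\min(d(x),r_1)$. Summing the first part of Lemma \ref{lem:inc} and using \eqref{eq:osc}, we get
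\begin{equation}\label{eq:step1}
|p^*(x)-\av{p^*}_{x,r(x)}|\lesssim\ve^2m^2+1.
\end{equation}
The same bound holds for $p$ at $y$. On the torus this already proves \eqref{eq:point}, since averages at scale $r_1$ are bounded by $C(r_1)$.

In the channel, let $\xi$ be the boundary point nearest to $x$. By symmetry we may assume it lies on $\{x_2=0\}$. Set $R=|x-\xi|+|y-\xi|$. Both $Z$ and $W$ fix the walls, so Morrey's inequality gives $|x-y|\lesssim m\,d(z)$ for each $z\in\{x,y\}$ with $d(z)<r_1$. For such $z$ it follows that
\begin{equation}\label{eq:R}
R\lesssim m\,d(z).
\end{equation}

Suppose first that $R\ge r_1$. If $d(x)\geq r_1$, the average in \eqref{eq:step1} is at most $C(r_1)$. Otherwise \eqref{eq:R} shows that there are $O(\log m)$ dyadic radii between $r(x)$ and $r_1$. By \eqref{eq:oscp}, the averages of $p^*$ at consecutive radii differ by $O(m)$. The same applies to $p$, and \eqref{eq:point} follows.

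Suppose now that $R<r_1$, and let $\bar R\in[R,2R)$ be dyadic. The same chain of averages gives
\[
|\av{p^*}_{x,r(x)}-\av{p^*}_{\xi,\bar R}|+|\av p_{y,r(y)}-\av p_{\xi,\bar R}|\lesssim m\log m.
\]
For $\bar R\le r<r_1$, apply the second part of Lemma \ref{lem:inc} at $\xi$ to both $p^*$ and $p$, and add. The wall shears are $\gamma$ and $-\gamma$, so the two wall integrals cancel. Since $Q_{2r}(\xi)\subset Q_{4r}(x)\cap Q_{4r}(y)$, the errors can be summed by \eqref{eq:osc}. This gives
\[
|\av{p^*}_{\xi,\bar R}+\av p_{\xi,\bar R}|\lesssim\ve^2m^2+C(r_1),
\]
which completes the proof of \eqref{eq:point}.

By \eqref{eq:sum} and Young's inequality, for any $\delta>0$ we can choose $r_1$ so that
\[
|F|\le\delta\,(\cM+\tilde\cM\circ Z)+C_\delta\quad\text{a.e.}
\]
Recall that $Z$ preserves measure and that $|DW|\circ Z=|F|$. The maximal theorem bounds the $L^k$ norms of $\cM$ and $\tilde\cM\circ Z$ by $C\norm F_{L^k}$, with $C$ independent of $k\ge200$. These norms are finite by Lemma \ref{lem:W2s}. Taking $\delta=1/(4C)$ gives a bound for $\norm F_{L^k}$ that is independent of $k$.
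\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:unique}}\label{sec:proof}

Now $\rho^{\pm1}$ is bounded and $g\lesssim1+G$. By \eqref{eq:g}--\eqref{eq:gradF} and \eqref{eq:sum}, the functions $F$, $p^*$ and $q:=p\circ Z$ belong to $H^1(\Omega)$. The identities of Lemma \ref{lem:id} then hold almost everywhere. Multiplying \eqref{eq:strong} by $\cV$, we find
\begin{equation}\label{eq:boch}
|\nabla L|^2=\{\vp,q\}-\{\log\rho,\re\zeta\}-f\cdot\cV.
\end{equation}

\begin{lemma}\label{lem:holder}
$F$ and $q$ are H\"older continuous on $\bar\Omega$.
\end{lemma}

\begin{proof}
Fix $x\in\bar\Omega$ and put
\[
I(r)=\int_{Q_r(x)}G^2,\qquad D(r)=\int_{Q_r(x)}\big(|\nabla F|^2+|\nabla p^*|^2\big).
\]
Then $I\lesssim D$. Suppose that either $2r\le d(x)$ or $r\ge2d(x)$. Test \eqref{eq:boch} with a cutoff between $B_r(x)$ and $B_{2r}(x)$, and integrate the Jacobians by parts so that $L$ is not differentiated. In the first case we subtract from $L$ its mean on the annulus. In the second we use the branch with zero trace, so no boundary term appears. Poincar\'e's inequality on the annulus gives
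\[
I(r)\lesssim\big(I(2r)-I(r)\big)^{1/2}\big(D(2r)+r^2\big)^{1/2}+rD(2r)^{1/2}.
\]
The condition on $r$ excludes at most two dyadic radii. Among $k\geq 5$ consecutive annuli, choose an allowed one that carries the least part of $I$. We obtain
\[
I(2^{-k}r)\lesssim k^{-1/2}D(r)+C_kr^2.
\]

Next, \eqref{eq:g} and \eqref{eq:gradF} give $|\nabla F|+|\nabla p^*|\lesssim|p_1^*|+G+1$. So \eqref{eq:necas} with $s=2$ implies
\[
D(\theta r)\lesssim I(r)+\theta^2D(r)+r^2\qquad(0<\theta<1).
\]
For $k$ large and $\theta$ small, the last two estimates yield $D(\theta2^{-k}r)\le\frac12D(r)+Cr^2$. Iterating, $D(r)\lesssim r^{2\beta}$ for some $\beta>0$, uniformly in $x$. Morrey's lemma and \eqref{eq:sum} finish the proof.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Lemma \ref{lem:holder} shows that $Z\in\cD$. By Lemma \ref{lem:strong}, it is a minimizer. The original minimizing sequence converges weakly to $Z$ with convergent energies, so it converges strongly. Any minimizer is the limit of a constant minimizing sequence, so it remains only to prove that $Z$ is smooth.

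Equation \eqref{eq:strong} reads $\dv(F-q\cof F)=-f$. Differentiate it in $x_1$ and change to the variable $y=Z(x)$. With $U=(Z_1-e_1)\circ W$ and $\pi=q_1\circ W$, we obtain, for any constant $p_0$,
\[
\dv\big(DU\,(FF^T)\circ W-(p-p_0)\cof DU\big)-\nabla\pi=-(\partial_1f)\circ W,\qquad\dv U=0,
\]
and $U=0$ on $\partial\Omega$. Here we used $\dv\cof DU=0$. The coefficients are H\"older continuous. If $p_0=p(y_0)$, they satisfy the Legendre condition near $y_0$. Schauder theory for Stokes systems shows that $DU$ and $\pi$ are H\"older continuous up to the walls, and hence so are $\partial_1F$ and $q_1$.

The remaining derivatives are found algebraically. Put $n=\cof(F)e_2\ne0$. Equation \eqref{eq:strong} expresses $Z_{22}-q_2n$, and the relation $\partial_2\det F=0$ expresses $n\cdot Z_{22}$, in terms of quantities already controlled. Thus $Z\in C^{2,\beta}(\bar\Omega)$ and $q\in C^{1,\beta}(\bar\Omega)$. Repeating the argument for higher derivatives proves smoothness. \hfill$\Box$

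\medskip
\noindent\textbf{Proof of Theorem \ref{thm:unique}.}
The functional $J_a$ is half the squared distance to $S$ in a Hilbert norm. Let $Z$ be a projection of $S$. By the equality case of the triangle inequality, $Z$ is the only projection of $S+t(Z-S)$ for $0<t\le1$. These maps are smooth by Theorem \ref{thm:main}, and they tend to $S$ in $C^\infty$ as $t\to0$.

Now let $S=(x_1,1-x_2)$. The set of minimizers is invariant under conjugation by horizontal translations. If it were finite, each minimizer would commute with these translations, and would therefore be a shear $(x_1+h(x_2),x_2)$. No shear does better than the identity.

Take an ellipse in $\Omega$ with a vertical major axis and with center $c$ at height $1/2$. Twisting along homothetic ellipses gives $Y\in\cD$ that equals $2c-x$ on this ellipse and equals $x$ outside a slightly larger one. On the ellipse, $|Y-S|^2=4(x_1-c_1)^2$, whereas $|\id-S|^2=4(x_2-c_2)^2$. So $\norm{Y-S}_{L^2}<\norm{\id-S}_{L^2}$ if the transition layer is thin. Hence $J_a(Y)<J_a(\id)$ for small $a$, a contradiction. \hfill$\Box$

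\section{Application to the Navier--Stokes equations}

Here $\Omega$ is the torus and $\norm\cdot$ is the $L^2$ norm. We drop the superscript $\tau$ from $v_n^\tau$, and put
\[
u^n=\frac{Z_{n+1}-\id}\tau,\qquad d_n=\norm{u^n-v_n},\qquad\theta_n=\frac{d_n}\mu+\tau\norm{Du^n}.
\]
Then $v_{n+1}\circ Z_{n+1}=u^n$. For every smooth divergence-free $\xi$, the Euler--Lagrange equation is
\begin{equation}\label{eq:weak}
\int_\Omega(u^n-v_n)\cdot\xi(Z_{n+1})+\mu\tau\int_\Omega Du^n:D(\xi\circ Z_{n+1})=0.
\end{equation}

\subsection{Energy dissipation}
The field $v_{n+1}$ is not divergence free, so it cannot be used in \eqref{eq:weak}. For this reason the energy inequality is not automatic.

\begin{lemma}\label{lem:energy}
There are constants $\theta_*,C_*>0$ such that, if $\theta_n\le\theta_*$,
\[
\norm{v_{n+1}}^2+d_n^2+2\mu\tau(1-C_*\theta_n)\norm{Du^n}^2\le\norm{v_n}^2.
\]
\end{lemma}

\begin{proof}
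Write $Z=Z_{n+1}$, $u=u^n$ and $w=v_{n+1}$. Equation \eqref{eq:strong} holds with $f=(v_n-u)/\mu$. On the torus, \eqref{eq:boch} is valid with $e_1$ replaced by any unit vector $e$. Integrating it and using Cauchy--Schwarz, we get
\[
\int_\Omega\frac{|\nabla(Fe)|^2}{|Fe|^2}\le\int_\Omega\frac{|f|^2}{|Fe|^2}.
\]
Since $\det F=1$, the mean of $|Fe|^{-2}$ over the unit circle is one. Averaging over $e$ gives $\int_\Omega|\nabla F|^2/|F|^2\le2\norm f^2$.

Hence $\lambda=\log(1+|F-I|)$ satisfies $\norm\lambda_{H^1}\lesssim\theta_n$. Expand $(e^\lambda-1)^4$ in a power series and use the Gagliardo--Nirenberg inequalities
\[
\norm\lambda_{L^j}^j\le(C\sqrt j)^j\norm\lambda^2\norm\lambda_{H^1}^{j-2}.
\]
The result is
\begin{equation}\label{eq:L4}
\norm{F-I}_{L^4}^4\lesssim\theta_n^2\norm{F-I}^2.
\end{equation}

We have $Z^{-1}=\id-\tau w$. It follows that $\dv w=\tau\det Dw$, that $F\circ Z^{-1}=I-\tau\cof(Dw)^T$, and that $|Dw|\circ Z=|Du|$. Solve $\Delta\psi=\tau\det Dw$ and take $\xi=w-\nabla\psi$ in \eqref{eq:weak}:
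\[
\int_\Omega(u-v_n)\cdot u+\mu\tau\norm{Du}^2=\int_\Omega(u-v_n)\cdot\nabla\psi(Z)+\mu\int_\Omega(FF^T)\circ Z^{-1}:D^2\psi.
\]
By Wente's inequality, the first term on the right is at most $Cd_n\tau\norm{Du}^2$. In the second, the terms of degree zero and one in $Dw$ integrate to zero, because $\dv\cof Dw=0$. The rest is at most $C\mu\tau^3\norm{Du}_{L^4}^4$, which is at most $C\mu\tau\theta_n^2\norm{Du}^2$ by \eqref{eq:L4}. Since $\norm u=\norm w$, the lemma follows.
\end{proof}

\subsection{Convergence to Eulerian and Lagrangian solutions}\mbox{}

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:NS}.}
The Leray solution is unique, belongs to $C([0,T];L^2)$, and satisfies the energy equality \cite{Temam}. Fix a small $\delta>0$, and let $N$ be the first index with $\norm{v_N-v(N\tau)}>\delta$. Suppose that $N\tau\to t_*\le T$ along a sequence $\tau\to0$. We derive a contradiction.

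There is a finite set of smooth divergence-free fields such that every $v(t)$, $t\le T$, is within $\delta$ of one of them in $L^2$. Their time-$\tau$ flows are competitors in \eqref{eq:scheme}. For $n<N$ and small $\tau$, this gives
\[
d_n^2+\mu\tau\norm{Du^n}^2\le9\delta^2.
\]
If $\delta$ is small, Lemma \ref{lem:energy} therefore applies with $C_*\theta_n\le1/2$. Consequently
\begin{equation}\label{eq:bounds}
\max_{n\le N}\norm{v_n}^2+\sum_{n<N}\big(d_n^2+\tau\norm{Du^n}^2\big)\lesssim1,\qquad\sum_{n<N}\tau\theta_n^2\to0.
\end{equation}
Taylor expansion in \eqref{eq:weak} gives
\[
\int_\Omega(v_{n+1}-v_n)\cdot\xi=\tau\int_\Omega\big(v_n\cdot D\xi\,u^n-\mu Du^n:D\xi\big)+O\big(\tau^2\norm\xi_{C^2}\norm{u^n}_{H^1}^2\big).
\]
Let $\PP$ be the Leray projection. Since $\dv u^n=-\tau\det Du^n$, Wente's inequality gives $\norm{u^n-\PP u^n}\lesssim\tau\norm{Du^n}^2$.

Let $u^\tau$ be the piecewise constant interpolation of the $u^n$. By \eqref{eq:bounds} and the Aubin--Lions lemma, $u^\tau$ converges in $L^2((0,t_*)\times\Omega)$ to a weak solution with datum $v_0$ in the energy class. By uniqueness, this solution is $v$. The discrete equation also gives $\PP v_N\rightharpoonup v(t_*)$.

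The weights $1-C_*\theta_n$ tend to one in measure. So Lemma \ref{lem:energy} and lower semicontinuity imply
\[
\limsup\norm{v_N}^2\le\norm{v_0}^2-2\mu\int_0^{t_*}\norm{Dv}^2dt=\norm{v(t_*)}^2.
\]
Therefore $v_N\to v(t_*)$ strongly, which contradicts the definition of $N$. This proves (a). The same argument shows that $u^\tau\to v$ in $L^2((0,T)\times\Omega)$.

For (b) we use the logarithmic functional of Crippa and De Lellis \cite{CDL}. Let $X^\tau$ and $\bar X^\tau$ be the piecewise linear and piecewise constant interpolations of the $X_n$. Then $\partial_tX^\tau=u^\tau\circ\bar X^\tau$, and both $\bar X^\tau$ and $X$ preserve measure. With $M$ the maximal operator, we have $|v(x)-v(x')|\lesssim(M|Dv|(x)+M|Dv|(x'))|x-x'|$. Hence, for $\ve>0$,
\[
\frac d{dt}\int_\Omega\log\Big(1+\frac{|X^\tau-X|}\ve\Big)\lesssim\frac{\norm{u^\tau-v}}\ve+\norm{Dv}\Big(1+\frac{\tau\norm{u^\tau}}\ve\Big).
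\]
Integrate in time and let $\tau\to0$. The resulting bound is independent of $\ve$, so letting $\ve\to0$ proves (b). \hfill$\Box$

\appendix

\section{Smoothing in $\cD$}

\begin{lemma}\label{lem:density}
Every $Y\in\cD$ is a limit of maps in $\cD_0$, uniformly and in $H^1$.
\end{lemma}

\begin{proof}
Smooth area-preserving maps of an open or closed surface are dense among $C^1$ ones in the Whitney $C^1$ topology \cite{Zehnder,Avila}. So we may assume that $Y$ is smooth in $\Omega$. This settles the case of the torus.

In the channel, write $y=Y(x)$. On the wall $\{x_2=0\}$ we have $\partial y_2/\partial x_2=1$, so $(x_1,y_2)$ are coordinates near it. The form $(x_2-y_2)\,dx_1+(y_1-x_1)\,dy_2$ is closed and vanishes on the wall. It therefore equals $d\Gamma$ for a periodic $C^2$ function $\Gamma(x_1,y_2)$ with $\Gamma=0$ and $\nabla\Gamma=0$ on the wall.

Replace $\Gamma$ by $\chi(y_2/\delta)\Gamma$, where $\chi$ vanishes near $0$ and equals $1$ on $[1,\infty)$. As $\delta\to0$, the second derivatives of this function stay bounded, and its mixed derivative is $o(1)$ on $\{y_2\le\delta\}$. Hence it generates a smooth area-preserving map that is the identity near the wall, has a bounded gradient, and equals $Y$ outside a strip of width $O(\delta)$. The other wall is treated in the same way.
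\end{proof}

\section{Results quoted in the proofs}\label{app:B}

\begin{enumerate}
\item \emph{Grayson} \cite{Grayson}. The curve shortening flow of a smooth embedded closed curve in a closed surface either is smooth for all time or shrinks the curve to a point.

\item \emph{Ne\v cas} (see \cite{Galdi}). Let $Q$ be a bounded Lipschitz domain and $1<s<\infty$. If a distribution $u$ satisfies $\nabla u=\dv H$ with $H\in L^s(Q)$, then $\norm{u-(u)_Q}_{L^s}\le C\norm H_{L^s}$. The constant is uniform for the truncated discs $Q_r(x)$.

\item \emph{Anisotropic Sobolev inequality} \cite{Troisi}. On a rectangle, if $u\in L^2$, $u_1\in L^{s_1}$ and $u_2\in L^{s_2}$ with $1<s_1,s_2<2$, then $u\in L^k$ for $2/k=1/s_1+1/s_2-1$.

\item \emph{Schauder theory for Stokes systems} \cite{GM}. Let $(U,\pi)\in H^1\times L^2$ solve $\dv(A\,DU)-\nabla\pi=\dv H$ and $\dv U=h$, in a disc, or in a half-disc with $U=0$ on the flat side. If $A,H,h\in C^\beta$ and $A$ satisfies the Legendre condition, then $DU$ and $\pi$ are locally $C^\beta$, up to the flat side.

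\item \emph{Wente} \cite{Wente}. On the torus, $\Delta\psi=\det Dw$ implies $\norm{\nabla\psi}_{L^2}\le C\norm{Dw}_{L^2}^2$.
\end{enumerate}

\end{document}
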